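\documentclass[12pt]{amsart}
\usepackage{times,amssymb,amsmath,amsthm,array}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm0}{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\numberwithin{equation}{section}

\def\rrr{\mathbb{R}}
\def\ccc{\mathbb{C}}
\def\hh{\mathbb{H}}
\def\ff{\mathbb{F}}
\def\fk{\mathfrak{k}}
\def\ft{\mathfrak{t}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Sharp Diameter Bounds for Sphere Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\subset O(n+1)$ be closed and not transitive on $S^n$. We show that $\diam(S^n/G)\geq\pi/6$ whenever $n\geq 4$, and that this constant is optimal. It follows that the least positive diameter of a quotient of a unit sphere of dimension at least two is $\frac12\arccos(\tan(\frac{3\pi}{10})/\sqrt3)$, and that it occurs only for $S^3$. We also prove that $\diam(S^n/G)\geq\pi/2-Ck^{-1/4}$, where $k$ is the cohomogeneity and $C$ is an absolute constant. The exponent is optimal. This settles a conjecture of Dunbar, Greenwald, McGowan and Searle, in odd as well as even dimensions.
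\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

When a compact group acts isometrically on a Riemannian manifold, the spaces of directions of the orbit space are quotients of round spheres. Their diameters measure how sharp the singularities of the orbit space are, and in positive curvature they constrain the topology of the manifold \cite{GM95}. It is therefore natural to ask how small such a quotient can be. Throughout, $S^n$ is the unit sphere of $V=\rrr^{n+1}$, $G$ is a closed subgroup of $O(n+1)$, and the {\it cohomogeneity} of $G$ is the dimension of $S^n/G$.

McGowan \cite{M93} found a lower bound for the diameters of spherical space forms, and Greenwald \cite{Gr00} showed that a positive lower bound for all non-transitive groups exists in each dimension $n\geq2$. Dunbar, Greenwald, McGowan and Searle computed the optimal bound in the first two dimensions \cite[Lemma 3.2 and Theorem A]{DGMS}. Put
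\[
\alpha=\arccos\Bigl(\frac{\tan(3\pi/10)}{\sqrt3}\Bigr)\approx\frac{\pi}{4.82}.
\]

\begin{thm0}[\cite{DGMS}]
For non-transitive $G$ one has $\diam(S^2/G)\geq\alpha$ and $\diam(S^3/G)\geq\alpha/2$. Both bounds are attained.
\end{thm0}

They also treated certain actions of cohomogeneity at most three on higher spheres. They conjectured that, for irreducible actions on even-dimensional spheres, the diameter tends uniformly to $\pi/2$ as the cohomogeneity grows \cite[Conjecture C]{DGMS}.

Two major advances followed. Gorodski, Lange, Lytchak and Mendes \cite{GLLM} proved that there is a positive lower bound independent of $n\geq 2$. They did not determine it; for connected groups their method gives about $1/30$. Green \cite{G20} proved the conjecture for finite groups, in the form $\diam(S^n/G)\geq\pi/2-C(\log n)^{-1/2}$. Gaps for special classes of actions were also obtained by Gauthier and Rossi \cite{GR18}, for connected unitary groups, and by Chen, Deng and Zhang \cite{CDZ26}, whose results include an explicit bound for groups of positive dimension acting on high-dimensional complex and quaternionic projective spaces.

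Our first result gives the optimal gap, with no restriction on the group or the cohomogeneity.

\begin{thma}
Let $n\geq2$ and let $G\subset O(n+1)$ be closed and non-transitive. Then
\[
\diam(S^n/G)\geq\begin{cases}\alpha/2&\text{if }n=3,\\ \pi/6&\text{if }n\neq3.\end{cases}
\]
In particular, the best constant in the gap theorem of \cite{GLLM} is $\alpha/2$.
\end{thma}

The cases $n=2,3$ are those quoted above, and what we prove is the case $n\geq4$. The value $\pi/6$ is attained by the cohomogeneity one actions of $SO(3)\times\{\pm1\}$ on $S^4$, of $SO(4)$ on $S^7$ and of $G_2$ on $S^{13}$; see \cite[Section 2]{DGMS}.

Our second result proves the conjecture and finds the rate of convergence.

\begin{thmb}
There is an absolute constant $C$ such that every closed $G\subset O(n+1)$ of cohomogeneity $k\geq1$ satisfies
\[
\diam(S^n/G)\geq\frac\pi2-Ck^{-1/4}.
\]
There are irreducible actions with $n$ even and $k$ arbitrarily large for which $\diam(S^n/G)\leq\pi/2-(2k)^{-1/4}$.
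\end{thmb}

For finite groups $k=n$, so the logarithm in Green's diameter bound is replaced by a power. His theorem finds a point far from {\it any} given orbit, and for that problem his rate is optimal; we gain by choosing the orbit.

\begin{corc}
If $n$ is sufficiently large and $G$ is non-transitive, then $\diam(S^n/G)\geq\pi/4$. This value is attained for every odd $n\geq3$.
\end{corc}

All our lower bounds rest on the inequality $\diam(S^n/G)\geq\dist(w,X)$, valid for any $w\in S^n$ and any nonempty $G$-invariant set $X\subset S^n$. Several ideas are borrowed. The use of the highest weight orbit comes from \cite{GS17,GLLM}. The reduction by normal subgroups and the use of volume for finite groups come from \cite{GLLM}. The passage to primitive groups, combined with a random choice of $w$, comes from \cite{G20}. As in \cite{GLLM,G20}, we depend on the classification of finite simple groups, and Theorem A also uses the tables in \cite{ATLAS,HM01}.

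Section \ref{S:conn} treats normalizers of connected irreducible groups. Section \ref{S:disc} treats all other groups and completes the proof of Theorem A. Section \ref{S:large} proves the lower bound in Theorem B. The last section shows that this bound is sharp and derives Corollary C. We write $N(K)$ for the normalizer of $K$ in $O(V)$.

\section{Connected Groups}\label{S:conn}

\begin{proposition}\label{P:conn}
Let $n\geq4$, and let $K\subset SO(V)$ be closed, connected, irreducible and non-transitive. Then $\diam(S^n/N(K))\geq\pi/6$.
\end{proposition}

Recall that the connected groups transitive on spheres are $SO(m)$, $U(m)$, $SU(m)$, $Sp(m)$, $Sp(m)U(1)$ and $Sp(m)Sp(1)$ in their standard representations, together with $G_2$, $Spin(7)$ and $Spin(9)$ on $\rrr^7$, $\rrr^8$ and $\rrr^{16}$ \cite[7.13]{B87}. The main case of the proposition is the following lemma.

\begin{lemma}\label{L:simple}
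Let $W$ be a nontrivial self-dual irreducible complex representation, with highest weight $\lambda$, of a compact connected simple group $K$. Let $V$ be the real form of $W$ if $W$ is orthogonal, and let $V=W$ if $W$ is symplectic. Put $P=V\cap(W_\lambda\oplus W_{-\lambda})$, and let $X$ be the set of unit vectors in $\bigcup_{g\in K}gP$. If $K$ is not transitive on the unit sphere of $V$, then $\dist(w,X)\geq\pi/6$ for some unit vector $w\in V$.
\end{lemma}

\begin{proof}
Write the Lie algebra as $\fk=\ft\oplus\bigoplus_{\beta>0}\fk_\beta$, where the $\fk_\beta$ are the real root planes. We regard weights as elements of $\ft$, so that $H\in\ft$ acts on $W_\mu$ by $i\ip{\mu}{H}$. The invariant inner product is scaled so that long roots have squared length $2$. Put $\Lambda=|\lambda|^2$.

For a unit vector $w$, consider the quadratic form $q_w(Y)=|Yw|^2$ on $\fk$, and let $\|q_w\|$ be its largest eigenvalue. If $Y=\mathrm{Ad}_g\lambda/|\lambda|$, then $-Y^2$ is a nonnegative operator which equals $\Lambda$ on $gP$. Hence
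\begin{equation}\label{E:key}
\Lambda\cos^2\dist(w,X)\leq\|q_w\|,
\end{equation}
and it is enough to find $w\in V$ with $\|q_w\|\leq\frac34\Lambda$.

Let $u\in W_\mu$ be a unit vector. Then $q_u$ is invariant under the maximal torus, so the displayed decomposition of $\fk$ is $q_u$-orthogonal and $q_u$ has a single eigenvalue on each $\fk_\beta$. On $\ft$ we have $q_u(H)=\ip{\mu}{H}^2$. If $u$ has weight $m$ in a representation of spin $j$ of the $\mathfrak{su}(2)$ belonging to $\beta$, where $-j\leq m\leq j$, then the eigenvalue on $\fk_\beta$ is
\begin{equation}\label{E:spin}
\tfrac12|\beta|^2\bigl(j(j+1)-m^2\bigr).
\end{equation}
In general the eigenvalue is a weighted mean of such numbers. If $\mu$ is conjugate to $\lambda$ under the Weyl group, it equals $\frac12|\ip{\mu}{\beta}|$.

\smallskip\noindent
{\bf Case 1: zero is a weight.} Here $\lambda$ lies in the root lattice and $W$ is orthogonal. We take $w$ in $V_0=V\cap W_0$. If spin $j$ contributes to the eigenvalue on $\fk_\beta$, then $j$ is an integer and $j\beta$ is a weight, so $j^2|\beta|^2\leq\Lambda$. For $j\geq2$ the number \eqref{E:spin} is thus at most $\frac{j+1}{2j}\Lambda\leq\frac34\Lambda$. For $j=1$ it is $|\beta|^2$. Measured in units of the least squared length of a root, $\Lambda$ is an integer and $|\beta|^2\in\{1,2,3\}$. So $|\beta|^2\leq\frac34\Lambda$ unless $|\beta|^2=\Lambda$, in which case $\beta$ is conjugate to $\lambda$.

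We may therefore assume that $\lambda$ is a root, and we need only consider its conjugates $\beta$. For these, spin $1$ occurs exactly once in $\bigoplus_jW_{j\beta}$ and higher spins do not occur. Let $z_\beta\in V_0$ be a unit zero weight vector of this spin $1$ summand. The eigenvalue of $q_w$ on $\fk_\beta$ is $\Lambda\ip{w}{z_\beta}^2$, and the Weyl reflection $s_\beta$ acts on $V_0$ as the reflection in $z_\beta^\perp$. For roots $\beta,\gamma$ of equal length, $s_\beta s_\gamma$ has order at most $3$. Hence distinct vectors among the $\pm z_\beta$ make angles of at least $\pi/3$.

If $\dim V_0\geq2$, take $w$ at angle exactly $\pi/6$ from one of these vectors. It is then at angle at least $\pi/6$ from all of them, so $\|q_w\|\leq\frac34\Lambda$. Finally, $\dim V_0$ is the number of simple roots of length at most $|\lambda|$. It equals $1$ only for $SO(2r+1)$ on $\rrr^{2r+1}$ and $G_2$ on $\rrr^7$, which are transitive.

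\smallskip\noindent
{\bf Case 2: zero is not a weight and $K$ has rank one.} Then $W$ has half-integer spin $j\geq3/2$, and $\Lambda=2j^2$. Take $w$ of weight $m=1/2$, so that $\|q_w\|=j(j+1)-\frac14$. Every unit $Y\in\fk$ satisfies $-Y^2\geq\frac12$ on $W$. The argument for \eqref{E:key} therefore gives
\[
\cos^2\dist(w,X)\leq\frac{\|q_w\|-\frac12}{\Lambda-\frac12}=\frac{2j+3}{4j+2}\leq\frac34.
\]

\noindent
{\bf Case 3: zero is not a weight and $K$ has rank $r\geq2$.} There is a conjugate $\mu$ of $\lambda$ with
\begin{equation}\label{E:mu}
-\Lambda/2\leq\ip{\lambda}{\mu}\leq0.
\end{equation}
By self-duality we only need $|\ip{\lambda}{\mu}|\leq\Lambda/2$. The mean of $\ip{\lambda}{\mu}^2$ over the Weyl orbit is $\Lambda^2/r$, which suffices if $r\geq4$. Otherwise $K$ has type $B_2$, $B_3$, $C_3$ or $D_3$, since $\lambda$ has order two modulo the root lattice. For $B_2$, rotate $\lambda$ by $\pi/2$. In rank three, write $\lambda=(a,b,c)$ with $|c|$ smallest and take $\mu=(b,-a,-c)$.

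Assume for the moment that
\begin{enumerate}
\item[(i)] $\Lambda\geq4/3$;
\item[(ii)] if $W$ is orthogonal, then $\lambda+\mu$ is not a root and $2\lambda$ is not a sum of two roots.
\end{enumerate}
By (i) and \eqref{E:mu}, both $2\lambda$ and $\lambda-\mu$ are longer than any root. Choose unit vectors $u\in W_\lambda$ and $v\in W_\mu$. In the symplectic case put $x=u$ and $y=v$. In the orthogonal case put $x=(u+\bar u)/\sqrt2$ and $y=(v+\bar v)/\sqrt2$. Comparing weights shows that $q_x=q_u$, that $q_y=q_v$, and that
\[
\ip{Hx}{Yy}=\ip{Hy}{Yx}=0\qquad(H\in\ft,\ Y\in\fk).
\]
Let $w=(x+y)/\sqrt2$. Then $\ft$ and $\ft^\perp$ are $q_w$-orthogonal. For a unit vector $H\in\ft$,
\[
q_w(H)=\tfrac12\bigl(\ip{\lambda}{H}^2+\ip{\mu}{H}^2\bigr)\leq\tfrac12\bigl(\Lambda+|\ip{\lambda}{\mu}|\bigr)\leq\tfrac34\Lambda.
\]
On $\ft^\perp$ we use $q_w\leq q_x+q_y$. The eigenvalue of $q_x+q_y$ on $\fk_\beta$ is
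\[
e_\beta=\tfrac12\bigl(|\ip{\lambda}{\beta}|+|\ip{\mu}{\beta}|\bigr)=\tfrac12\max_\pm|\ip{\lambda\pm\mu}{\beta}|\leq\tfrac12|\beta|\sqrt{3\Lambda}.
\]
This is at most $\frac34\Lambda$ if $|\beta|\leq1$ or if $\Lambda\geq8/3$. Otherwise $\beta$ is long, so $\ip{\lambda}{\beta}$ and $\ip{\mu}{\beta}$ are integers. If $2\leq\Lambda<8/3$, then $e_\beta<2$, so $e_\beta\leq\frac32\leq\frac34\Lambda$. If $\Lambda<2$, both integers have modulus at most $1$, so $e_\beta\leq1\leq\frac34\Lambda$. Thus $\|q_w\|\leq\frac34\Lambda$.

It remains to examine (i) and (ii). They hold when $\Lambda>2$, because $|\lambda+\mu|^2\geq\Lambda$. If $\Lambda\leq2$, then $\lambda$, not being a root, has inner product $1$ with the highest root, and so it is a fundamental weight. Table \ref{Ta:small} lists the self-dual fundamental representations with $\Lambda\leq2$ and no zero weight.

\begin{table}[ht]
\caption{Small Representations in Case 3}\label{Ta:small}
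\begin{tabular}{lcl}
Representation & $\Lambda$ & Remark\\ \hline
standard, of $C_r$ or $D_r$ & $1/2$, $1$ & transitive\\
(half-)spin, of $B_2,B_3,B_4,D_4$ & $r/4$ & transitive\\
spin, of $B_5$ & $5/4$ & symplectic\\
(half-)spin, of $B_6,D_6$ & $3/2$ & symplectic\\
$\wedge^3\ccc^6$ of $A_5$, $\wedge^3_0\ccc^{2r}$ of $C_r$, $\ccc^{56}$ of $E_7$ & $3/2$ & symplectic\\
(half-)spin, of $B_7,B_8,D_8$ & $r/4$ & orthogonal\\
$\wedge^4\ccc^8$ of $A_7$ & $2$ & orthogonal
\end{tabular}
\end{table}

The rows with $\Lambda=3/2$ satisfy (i) and (ii). In the last two rows, $\lambda$ has seven or eight coordinates, all equal to $\pm\frac12$, and we take for $\mu$ a conjugate obtained by changing four signs. Then \eqref{E:mu} holds, and so does (ii), because a root has at most two nonzero coordinates. Finally, the spin representation of $B_5$ is the restriction of a half-spin representation of $D_6$, with the same $P$. Its set $X$ is contained in that of $D_6$, so the same $w$ works.
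\end{proof}

\begin{proof}[Proof of Proposition \ref{P:conn}]
Suppose first that $V$ has complex type. Let $X$ be the set of unit highest weight vectors, for all choices of Borel subalgebra. It is an orbit of $K\cdot U(1)$ and is invariant under $N(K)$. If $X$ were the whole sphere, then $K\cdot U(1)$ would be $U(m)$ or $Sp(m)U(1)$, and $K$ would be transitive. By a theorem of Kostant, the cone over $X$ is an intersection of complex quadrics \cite{L82}. So some nonzero quadratic form vanishes on $X$. In suitable unitary coordinates it is $\sum a_jz_j^2$, with $a_1\geq a_2\geq\dots\geq0$. Then $|z_1|^2\leq\sum_{j>1}|z_j|^2$ on $X$, and the first basis vector has distance at least $\pi/4$ from $X$.

If $V$ has quaternionic type, we replace $K$ by $K\cdot Sp(1)$. This group has real type and is normalized by $N(K)$. It is not transitive, since otherwise $K=Sp(m)$.

We may thus assume that $V$ has real type. Then $K$ is semisimple, and $V\otimes\ccc$ is a tensor product of self-dual irreducible representations of the simple factors, an even number of which are symplectic. Let $X$ consist of the unit vectors $\sqrt2\,\mathrm{Re}\,z$, where $z$ runs over all unit highest weight vectors of $V\otimes\ccc$. This set is $N(K)$-invariant. If there is only one tensor factor, or if there are two and one of them is $\ccc^2$, then $X$ is the set in Lemma \ref{L:simple}, and we are done.

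In all other cases we can group the factors so that $V\otimes\ccc=W'\otimes W''$, where $W'$ and $W''$ are both orthogonal of dimension at least $3$, or both symplectic of dimension at least $4$. Put $s=3$ or $s=4$ accordingly. Choose orthonormal systems $e_1,\dots,e_s\in W'$ and $f_1,\dots,f_s\in W''$ which are real in the first case and paired by the quaternionic structures in the second. Then $w=s^{-1/2}\sum e_j\otimes f_j$ lies in $V$. Every highest weight vector $z$ is a product vector, so $\ip{w}{\sqrt2\,\mathrm{Re}\,z}^2\leq2/s<3/4$.
\end{proof}

\section{Disconnected Groups}\label{S:disc}

In this section $n\geq4$. We first bound the diameter for normalizers of two kinds of irreducible groups $L$, and then reduce Theorem A to these and to Proposition \ref{P:conn}.

Let $\ff\in\{\rrr,\ccc,\hh\}$ be the commutant of $L$, and let $\ff^1$ be its group of unit scalars. A {\it line} means an $\ff$-line in $V$. The space $S^n/N(L)$ is the quotient of the projective space $S^n/\ff^1$ by $\Gamma=N(L)/\ff^1$. Distances in this projective space are angles between lines. In particular, $\hh P^1$ is a $4$-sphere of radius $1/2$.

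\subsection{Classification of the large quasi-simple groups}

Let $L$ be finite and quasi-simple, with simple quotient $S$. Then $S\subset\Gamma\subset\Aut S$. Let $d$ be the degree of the associated irreducible complex character. Thus $d=n+1$ if $\ff=\rrr$, and $d=(n+1)/2$ otherwise. Define
\[
\tau=2^{d-1}\sqrt{d-1},\qquad\tau=4^{d-1},\qquad\tau=\frac{4^{d-1}}{3d-2}
\]
for $\ff=\rrr,\ccc,\hh$ respectively.

\begin{lemma}\label{L:vol}
If $\Gamma$ preserves a nonempty set of at most $\tau$ lines, then $\diam(S^n/N(L))\geq\pi/6$.
\end{lemma}

\begin{proof}
It suffices to show that a ball of radius $\pi/6$ occupies at most the fraction $1/\tau$ of the projective space, since then smaller balls about our lines cannot cover. For $\ff=\rrr$ this fraction is
\[
\frac{\int_0^{\pi/6}\sin^{d-2}t\,dt}{\int_0^{\pi/2}\sin^{d-2}t\,dt}\leq\frac{2}{\sqrt3}\cdot\frac{2^{1-d}}{d-1}\cdot\sqrt{\frac{2(d-1)}{\pi}}<\frac1\tau.
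\]
Here we used $\cos t\geq\sqrt3/2$ in the numerator and Wallis' inequality in the denominator. For $\ccc$ and $\hh$, a ball of radius $t$ occupies the fractions $\sin^{2d-2}t$ and $(1+(d-2)\cos^2t)\sin^{2d-4}t$. At $t=\pi/6$ these equal $1/\tau$.
\end{proof}

So only groups with $|\Aut S|>\tau$ need further attention.

\begin{lemma}\label{L:order}
Let $d>250$ be the degree of an irreducible projective representation of a nonabelian finite simple group $S$. If $S$ is not alternating, then $\log_2|\Aut S|\leq3(\log_2(2d+1))^2$. In all cases $|\Aut S|\leq2^{d-1}$, except for the deleted permutation representation of $A_{d+1}$.
\end{lemma}

\begin{proof}
Put $x=\log_2(2d+1)>8$, and note that $3x^2\leq d-1$. Sporadic groups have $|\Aut S|<2^{180}$.

Let $S$ be of Lie type with field parameter $q$, coming from an algebraic group of rank $r$ and dimension $\delta$. For Suzuki and Ree groups we let $q^2$ be the field size. Then $|\Aut S|\leq3q^{\delta+1}$. The degree bounds of Landazuri and Seitz \cite{LS74} give $q^r\leq2d+1$; the finitely many exceptions in their table have $q^r<500$, so they satisfy this too. For $E_8(q)$ the bounds give $q^{27}\leq d$. For classical groups we have $\delta\leq2r^2+r$ and $r\leq x$, whence $\log_2|\Aut S|\leq2x^2+2x+2$. For the other groups we have $\delta+1\leq20r$ except in type $E_8$, and in every case $\log_2|\Aut S|\leq20x+2$. Both bounds are less than $3x^2$.

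Finally let $S=A_l$. If $l\leq50$, then $|\Aut S|<2^{250}$. If $l>50$, every nontrivial irreducible projective representation other than the deleted permutation representation has $d\geq l(l-3)/4$ \cite[Section 4.1]{GLLM}, and this exceeds $1+\log_2l!$.
\end{proof}

For the deleted permutation representation of $A_{d+1}$, $d\geq5$, the group $\Gamma$ has an orbit of at most $4(d+1)\leq\tau$ lines. We set this family aside. Then $|\Aut S|>\tau$ forces $d\leq250$.

Hiss and Malle \cite{HM01} list all irreducible representations of quasi-simple groups of degree at most $250$, with their Frobenius--Schur indicators. We use the characteristic zero entries of the corrected list, together with their generic table for $L_2(q)$. Tables \ref{Ta:real} and \ref{Ta:nonreal} contain all those with $n\geq4$ and $|\Aut S|>\tau$. Group names, orders and characters are as in \cite{ATLAS}, and $\tau$ is rounded down. The last three columns are explained below.

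\begin{table}[p]
\caption{Large Quasi-Simple Groups of Real Type}\label{Ta:real}
\footnotesize
\begin{tabular}{rrllrc}
$d$&$\tau$&$L$&$H$ or configuration&Lines&Rule\\ \hline
5&32&$A_5$&$D_{10}$&$6\cdot2$&a\\
6&71&$L_2(7)$&$S_4$&$7\cdot2$&a\\
&&$U_4(2)$&$2^4{:}A_5$&$27\cdot2$&a\\
7&156&$L_2(7)$&$7{:}3$&$8\cdot2$&b\\
&&$L_2(8)$&$D_{18}$&$28\cdot3$&b\\
&&$L_2(13)$&$13{:}6$&$14\cdot2$&b\\
&&$U_3(3)$&$3^{1+2}{:}8$&$28\cdot2$&b\\
&&$S_6(2)$&$U_4(2)$&$56\cdot1$&a\\
8&338&$A_6$&$5$&$72\cdot4$&a\\
&&$L_2(8)$&$2^3{:}7$&$9\cdot3$&a\\
&&$2.A_8$, $2.A_9$&$E_8$ roots&$120\cdot2$&e\\
&&$2.S_6(2)$&$E_8$ roots&$120\cdot1$&e\\
&&$2.O_8^+(2)$&$E_8$ roots&$120\cdot2^*$&e\\
9&724&$A_6$&$3^2{:}4$&$10\cdot4$&b\\
&&$L_2(8)$&$D_{18}$&$28\cdot3$&b\\
&&$L_2(17)$&$17{:}8$&$18\cdot2$&b\\
10&1536&$M_{11}$&$M_{10}$&$11\cdot1$&a\\
11&3238&$M_{11}$&$L_2(11)$&$12\cdot1$&a\\
&&$M_{12}$&$M_{11}$&$12\cdot2$&a\\
12&6792&$L_3(3)$&$3^2{:}2S_4$&$13\cdot2$&a\\
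&&$2.M_{12}$&$M_{11}$&$12\cdot2$&a\\
13&14188&$L_2(25)$&Borel&$26\cdot4$&b\\
&&$S_4(5)$&Borel&$936\cdot2$&b\\
14&29536&$A_8$&$2^3{:}L_3(2)$&$15\cdot2$&a\\
&&$G_2(3)$&$L_3(3)$&$756\cdot2$&a\\
&&$J_2$&$2^{1+4}{:}A_5$&$315\cdot2$&a\\
15&61303&$S_6(2)$&Sylow $2$&$2835\cdot1$&b\\
16&126909&$2.A_{10}$&ten sets of $E_8$ roots&$1200\cdot2$&e\\
18&540423&$S_4(4)$&$2^3$&$122400\cdot4$&c\\
21&$4\cdot10^6$&$U_4(3)$&Sylow $3$&$4480\cdot8$&b\\
22&$9\cdot10^6$&$U_6(2)$&$2^9{:}L_3(4)$&$891\cdot6$&a\\
&&$M_{23}$&$M_{22}$&$23\cdot1$&a\\
&&$HS$&$M_{22}$&$100\cdot2$&a\\
&&$McL$&$U_4(3)$&$275\cdot2$&a\\
23&$10^7$&$M_{24}$&$M_{23}$&$24\cdot1$&a\\
&&$Co_3$&$McL$&$552\cdot1$&a\\
&&$Co_2$&$U_6(2)$&$4600\cdot1$&a\\
24&$4\cdot10^7$&$2.Co_1$&$Co_2$&$98280\cdot1$&a\\
26&$10^8$&${}^3D_4(2)$&$2^3$&$26417664\cdot3$&c\\
28&$6\cdot10^8$&$O_8^+(2)$&$2^3$&$21772800\cdot6$&c
\end{tabular}
\end{table}

\begin{table}[p]
\caption{Large Quasi-Simple Groups of Complex or Quaternionic Type}\label{Ta:nonreal}
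\footnotesize
\begin{tabular}{crrllrc}
$\ff$&$d$&$\tau$&$L$&$H$ or configuration&Lines&Rule\\ \hline
$\ccc$&3&16&$L_2(7)$, $3.A_6$&&&f\\
&4&64&$2.L_2(7)$&$7$&$24\cdot2$&d\\
&&&$2.U_4(2)$&roots of $G_{32}$&$40^*$&e\\
&&&$2.A_7$&&&f\\
&5&256&$L_2(11)$&$11$&$60\cdot2$&d\\
&&&$U_4(2)$&roots of $G_{33}$&$45\cdot2$&e\\
&6&1024&$3.A_6$, $6.A_6$&$5$&$72\cdot4$&d\\
&&&$3.A_7$, $6.A_7$&$7$&$360\cdot2$&d\\
&&&$2.L_2(11)$&$11$&$60\cdot2$&d\\
&&&$6.L_3(4)$&roots of $G_{34}$&$126\cdot4^*$&e\\
&&&$6_1.U_4(3)$&roots of $G_{34}$&$126\cdot8$&e\\
&7&4096&$U_3(3)$&$7$&$864\cdot2$&d\\
&8&16384&$4_1.L_3(4)$&$7{:}3$&$960\cdot12$&d\\
&10&262144&$2.M_{22}$&$11$&$40320\cdot2$&d\\
&11&$10^6$&$U_5(2)$&Sylow $2$&$13365\cdot2$&d\\
&12&$4\cdot10^6$&$6.Suz$&Leech lattice&$32760\cdot2$&e\\
&13&$10^7$&$S_6(3)$&Sylow $3$&$232960\cdot2$&d\\
&14&$6\cdot10^7$&$2.S_6(3)$&Sylow $3$&$232960\cdot2$&d\\ \hline
$\hh$&4&6&$2.A_5$, $2.A_6$&&&f\\
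&6&64&$2.A_5$&$5$&$12\cdot2$&d\\
&&&$2.L_2(7)$&$7$&$24\cdot2$&d\\
&&&$2.L_2(13)$&fourteen frames&$42^*$&e\\
&&&$U_3(3)$&root system $Q$&$63^*$&e\\
&&&$2.J_2$&&&f\\
&8&744&$2.A_6$&$5$&$72\cdot4$&d\\
&&&$2.L_2(17)$&$17$&$144\cdot2$&d\\
&10&9362&$U_5(2)$&root system $U$&$165\cdot2$&e\\
&12&123361&$U_3(4)$&$13$&$4800\cdot4$&d\\
&&&$2.S_4(5)$&Sylow $5$&$7488\cdot2$&d\\
&&&$2.G_2(4)$&Leech lattice&$8190\cdot2$&e
\end{tabular}
\end{table}

\subsection{Diameters for the quasi-simple groups}

\begin{proposition}\label{P:qs}
If $L\subset O(V)$ is finite, quasi-simple and irreducible, then $\diam(S^n/N(L))\geq\pi/6$.
\end{proposition}

\begin{proof}
An entry $i\cdot o$ in the tables means that $S$ preserves a set of at most $i$ lines and that $[\Gamma:S]\leq o$. Then $\Gamma$ preserves a set of at most $io\leq\tau$ lines, and Lemma \ref{L:vol} applies. In unstarred entries $o=|\Out S|$. Under rules (a)--(d), $i$ is the index of a subgroup $H\subset S$ of the given type that fixes a line, for the following reasons.

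\smallskip
(a) $H$ lifts to a subgroup of $L$ with a nonzero fixed vector. This is read off from the characters and permutation characters in \cite{ATLAS}.

(b) $d$ is odd, and $H$ is an extension of a normal subgroup of odd order by a $2$-group. The fixed space of the normal subgroup has odd dimension, so the $2$-group preserves a line in it.

(c) $L=S$, and commuting involutions have a common real eigenvector.

(d) Either $H$ is cyclic, or all its irreducible projective representations have degrees that are powers of one prime not dividing $d$. So the preimage of $H$ has a complex eigenvector.

(e) Here $L$ preserves a known configuration; see \cite{ATLAS}. The groups $G_{32},G_{33},G_{34}$ are the unitary reflection groups of \cite{ST54}, and $Q,U$ are the quaternionic root systems of \cite{C80}. The $196560$ minimal vectors of the complex and quaternionic Leech lattices lie on $196560/6$ and $196560/24$ lines. For $2.A_{10}$, take the $120$ root lines in an $8$-dimensional summand for $2.A_9$, and their translates by the ten cosets. For $2.L_2(13)$, each of the $14$ Sylow $13$-subgroups splits $\hh^3$ into three inequivalent lines.

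\smallskip
Five entries are starred. For $O_8^+(2)$ and $L_3(4)$, the group $\Out S$ permutes the three double covers transitively, so $[\Gamma:S]\leq|\Out S|/3$. In the other three cases the set of lines is already $\Gamma$-invariant. This is clear for $2.L_2(13)$. For $2.U_4(2)$ and $U_3(3)$, the set consists of the lines orthogonal to those hyperplanes on which a noncentral element of $L$ acts as a scalar.

\smallskip
The six groups marked (f) are handled directly.

\smallskip\noindent
{\bf $L_2(7)$ on $\ccc^3$.} Let $X$ be the set of fixed lines of the $21$ involutions. Since $\mathrm{Sym}^2\ccc^3$ is irreducible, Schur's lemma gives $\sum_{x\in X}\cos^4\dist(w,x)=21/6$ for every line $w$. Let $w$ be an eigenline of an element of order $7$. This element permutes $X$ freely, so each term of the sum is at most $1/2$. Hence $\cos^2\dist(w,X)\leq1/\sqrt2<3/4$.

\smallskip\noindent
{\bf $3.A_6$ on $\ccc^3$ and $2.J_2$ on $\hh^3$.} Let $R$ be the set of involutions in $L$ whose fixed space is a line, and let $X$ be the set of these lines. The set $R$ maps bijectively to the $45$ involutions of $A_6$, or to the $315$ involutions of class $2A$ in $J_2$. We use two properties of these classes \cite{ATLAS,W86}. First, a product of two members has order at most $5$, and order $5$ occurs. Second, the members commuting with a given one generate a $2$-group, namely $D_8$ or $2^{1+4}$.

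If two lines of $X$ make an angle $\theta$, the product of their involutions is the $\ff$-linear extension of a rotation of $\rrr^3$ through $2\theta$. It has the same order as its image in $S$, so $\theta\geq\pi/5$. Choose $r,r'\in R$ with $rr'$ of order $5$. Let $g$ be a power of $rr'$ that rotates through $2\pi/5$, and let $w$ be its axis. Then $w\notin X$, since otherwise its involution would commute with both $r$ and $r'$.

Let a unit vector $x$ span a line of $X$, and let $t$ be the squared cosine of its angle with $w$. If $g$ preserves this line, then $t=0$. Otherwise
\[
t+(1-t)\cos\tfrac{2\pi}5=\mathrm{Re}\ip{gx}{x}\leq\cos\tfrac\pi5,
\]
which gives $t\leq(5+\sqrt5)/10<3/4$.

\smallskip\noindent
{\bf $2.A_7$ on $\ccc^4$.} Under $SU(4)\to SO(6)$, the group $A_7$ acts on the real form of $\wedge^2\ccc^4$. It does so by permuting coordinates on the sum-zero hyperplane $\rrr^6\subset\rrr^7$. If $p$ is the projection onto a line $\ell\subset\ccc^4$, then $i(2p-\frac12)\in\mathfrak{su}(4)$ acts on $\rrr^6$ as an orthogonal complex structure $J^\ell$. Up to sign, every orthogonal complex structure arises in this way. We regard $J^\ell$ as a skew $7\times7$ matrix annihilating $(1,\dots,1)$. The trace form of $\wedge^2\ccc^4$ is twice that of $\ccc^4$, so
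\begin{equation}\label{E:twistor}
\sum_{s<t}J^\ell_{st}J^{w}_{st}=4\cos^2\dist(\ell,w)-1.
\end{equation}

Each Sylow $7$-subgroup of $L$ has a one-dimensional fixed space. Let $X$ be the set of these lines. For $\ell\in X$, the matrix $J^\ell$ commutes with a subgroup $7{:}3$, whose commutant on $\rrr^6$ is $\ccc$. Hence $\pm\sqrt7J^\ell$ is, after relabelling, the matrix of Legendre symbols $(\frac{s-t}{7})$. In particular all off-diagonal entries of $J^\ell$ are $\pm1/\sqrt7$.

Choose $w$ with $\pm J^w=J'+(ab^T-ba^T)$, where
\[
J'_{st}=\tfrac25\Bigl(\sin\tfrac{2\pi(s-t)}5+\sin\tfrac{4\pi(s-t)}5\Bigr)\qquad(1\leq s,t\leq5),
\]
the other entries of $J'$ vanish, $a=(e_6-e_7)/\sqrt2$, and
\[
b=(2,2,2,2,2,-5,-5)^T/\sqrt{70}.
\]
This is possible because $J'$ is a complex structure on the sum-zero subspace of $\rrr^5$, whose complement in $\rrr^6$ has the orthonormal basis $a,b$. We have $\sum_{s<t}|J'_{st}|=4\sin\frac{2\pi}5<4$. Since $J^\ell b=-7J^\ell(e_6+e_7)/\sqrt{70}$, we also have $|a^TJ^\ell b|=1/\sqrt5$. So \eqref{E:twistor} is less than $4/\sqrt7+1/\sqrt5<2$, and $\cos^2\dist(w,X)<3/4$.

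\smallskip\noindent
{\bf $2.A_5$ and $2.A_6$ on $\hh^2$.} Under $Sp(2)\to SO(5)$, the group $S$ acts irreducibly on $\rrr^5$. It therefore permutes the coordinates of the sum-zero hyperplane in $\rrr^6$, with point stabilizer $H=D_{10}$ or $A_5$. The twelve coordinate permutations of $\pm(5,-1,\dots,-1)/\sqrt{30}$ are the only unit vectors fixed by a subgroup isomorphic to $H$. Hence $\Gamma$ permutes them. Their inner products with $(1,1,1,-1,-1,-1)/\sqrt6$ are $\pm1/\sqrt5$. The diameter is thus at least $\frac12\arccos(1/\sqrt5)>\pi/6$.
\end{proof}

\subsection{Diameters for the Heisenberg groups}

\begin{proposition}\label{P:heis}
Let $L\subset O(V)$ be irreducible with commutant $\ff$. Suppose that the center $Z$ of $L$ is the center of $\ff^1$, and that $L/Z$ is a finite elementary abelian $p$-group. Then $\diam(S^n/N(L))\geq\pi/6$.
\end{proposition}

\begin{proof}
If $\ff=\ccc$, then $L$ is a finite Heisenberg group with the scalars adjoined. Otherwise $p=2$ and $L$ is extraspecial. In each case $V=\ff^m$ with $m$ a power of $p$, and $L$ contains an elementary abelian subgroup $A$ of order $m$ with $A\cap Z=1$. We use the complex trace if $\ff=\ccc$ and the real trace otherwise, normalized by $\tr1=m$. Noncentral elements of $L$ have trace zero. Hence the operators $P_\chi=\frac1m\sum_{a\in A}\chi(a)a$, for the characters $\chi$ of $A$, are the projections onto $m$ orthogonal lines.

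Let $X$ be the set of lines obtained from all such $A$. It is invariant under $N(L)$. These lines are known as stabilizer states, and we recall the standard computation of their angles. For two pairs $(A,\chi)$ and $(A',\chi')$, put $B=\{(a,a')\in A\times A':aa'\in Z\}$. Then $\tr(P_\chi P_{\chi'})$ is $1/m$ times the sum over $B$ of the character $\chi(a)\chi'(a')aa'$, so it is $0$ or $|B|/m$. Fix $A$ and a corresponding orthonormal basis $e_1,\dots,e_m$. It follows that a unit vector on a line of $X$ has, for some $j$, exactly $p^j$ nonzero coordinates, all of the same modulus.

If $p$ is odd, then $w=(e_1+e_2)/\sqrt2$ satisfies $\cos^2\dist(w,X)\leq\max(\frac12,\frac2p)<\frac34$. If $p=2$ and $m\geq4$, then $w=(e_1+e_2+e_3)/\sqrt3$ satisfies $\cos^2\dist(w,X)\leq\max(\frac13,\frac23,\frac34)$. Since $n\geq4$, only $V=\hh^2$ remains. There the angles in $X$ are $\pi/4$ and $\pi/2$, so $X$ lies among the vertices of a regular cross-polytope in the $4$-sphere $\hh P^1$. The center of a facet has distance $\frac12\arccos(1/\sqrt5)>\pi/6$ from the nearest vertices.
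\end{proof}

\subsection{Diameters for the remaining subgroups of $\mathbf{O(n+1)}$}

Call a subgroup of $O(V)$ {\it scalar} if its linear span in $\mathrm{End}(V)$ is a division algebra. Such groups are called super-reducible in \cite{GLLM}.

\begin{lemma}[{\cite[Section 3]{GLLM}}]\label{L:normal}
If $\diam(S^n/G)<\pi/4$, then every normal subgroup of $G$ is irreducible or scalar.
\end{lemma}

\begin{proof}[Proof of Theorem A]
Suppose that $n\geq4$, that $G$ is non-transitive, and that $\diam(S^n/G)<\pi/6$. Then $G$ is irreducible. By Proposition \ref{P:conn} and Lemma \ref{L:normal}, the identity component $G_0$ is scalar. Choose a maximal division algebra $\ff\subset\mathrm{End}(V)$ among those that contain $G_0$, are closed under transposition, and are normalized by $G$. Replace $G$ by $G\cdot\ff^1$. This does not increase the diameter, and $G/\ff^1$ is finite.

Let $G_1$ be the centralizer of $\ff$ in $G$, and let $Z=G_1\cap\ff^1$ be the center of $\ff^1$. The subgroup $G_1\ff^1$ is all of $G$ unless $\ff=\ccc$, in which case it has index at most $2$. So $G_1\neq Z$, since otherwise $G$ would span an algebra of dimension at most $4$.

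\smallskip\noindent
{\bf Claim.} {\it A normal subgroup $M$ of $G$ that lies in $G_1$ but not in $Z$ is irreducible, with commutant $\ff$.}

\smallskip
If $M$ is reducible, then it spans a division algebra $\ff'$ commuting with $\ff$. By maximality the normal subgroup $M\ff^1$ is not scalar, so it is irreducible. But the simple modules of $\ff\otimes_\rrr\ff'$ have dimension at most $4$. Thus $M$ is irreducible, and its commutant is $\ff$ by maximality. This proves the claim.

\smallskip
Let $M/Z$ be a minimal normal subgroup of $G/Z$ inside the finite group $G_1/Z$. Suppose that it is elementary abelian. The center of $M$ cannot be irreducible, so it equals $Z$ by the claim. As $G\subset N(M)$, this contradicts Proposition \ref{P:heis}.

Hence $L=[M,M]$ is a central product of finite quasi-simple groups $L_1,\dots,L_r$, which are conjugate in $G$. It is irreducible by the claim, so $r\geq2$ by Proposition \ref{P:qs}. Each $L_j$ acts isotypically, and therefore spans a matrix algebra over $\rrr$, $\ccc$ or $\hh$. Being perfect, $L_j$ lies in the subgroup $K_j\cong SO(m)$, $SU(m)$ or $Sp(m)$ of the orthogonal elements of this algebra. The $K_j$ commute and are permuted by $G$. Their product $K$ is connected, is normalized by $G$, and is irreducible because it contains $L$. It has two isomorphic simple factors and $n\geq4$, so it is not transitive. This contradicts Proposition \ref{P:conn}.
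\end{proof}

\section{Large Cohomogeneity}\label{S:large}

In this section we prove the lower bound in Theorem B. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. All orbits are orbits of unit vectors.

The {\it Gaussian width} of a subset $X$ of a Euclidean space $E$ is $\omega(X)=\mathbb E\sup_{x\in X}\ip{\xi}{x}$, where $\xi$ is a standard Gaussian vector in $E$. Complex spaces are regarded as real ones for this purpose. For sets of unit vectors we have $\omega(X)\leq\sqrt{\dim_\rrr E}$, and
\begin{align}
\omega(X_1\cup\dots\cup X_m)&\leq\max_j\omega(X_j)+\sqrt{2\log m},\label{E:union}\\
\omega(\{x\otimes y:x\in X,\ y\in Y\})&\leq\sqrt2\,\bigl(\omega(X)+\omega(Y)\bigr).\label{E:tensor}
\end{align}
The first inequality follows from Gaussian concentration. The second is a form of Chevet's inequality. It follows from the Sudakov--Fernique theorem, since $|x\otimes y-x'\otimes y'|^2\leq2|x-x'|^2+2|y-y'|^2$. See \cite{V18} for these tools. Averaging over the direction of $\xi$, we find that every orbit $X\subset S^n$ satisfies
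\begin{equation}\label{E:width}
\cos\diam(S^n/G)\leq\frac{\omega(X)}{\mathbb E|\xi|}\leq\frac{C\,\omega(X)}{\sqrt{n+1}}.
\end{equation}

We construct orbits of small width in two lemmas. Call an irreducible closed subgroup $M\subset U(a)$, $a\geq2$, {\it basic} if it is connected and simple, or finite and quasi-simple, or contains the scalars $U(1)$ with $M/U(1)$ finite and elementary abelian. Call it {\it standard} if $a\geq9$ and $M$ is conjugate to $SU(a)$, $SO(a)$ or $Sp(a/2)$.

\begin{lemma}\label{L:basic}
If $M\subset U(a)$ is basic and not standard, then its normalizer $N$ in $U(a)$ has an orbit $X$ with $\omega(X)^2\leq C\sqrt a$.
\end{lemma}

\begin{proof}
We may assume that $a$ is large. Suppose first that $M$ is not connected. Then $N/U(1)$ is finite, and by \eqref{E:union} it suffices to find an orbit consisting of at most $\exp(C\sqrt a)$ circles.

In the elementary abelian case, $M/U(1)$ has order $a^2$ and $N/M$ embeds in its automorphism group. So $\log|N/U(1)|\leq C(\log a)^2$. By Lemma \ref{L:order}, the same bound holds if $M$ is quasi-simple and not a cover of an alternating group.

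Let $M$ be a cover of $A_l$. Its spin representations have degree exponential in $l$. By Rasala \cite{R77}, for large $l$ the irreducible representations of the symmetric group have degree at least $cl^3$, unless their diagram has a row or column of length at least $l-2$. So either $a\geq cl^3$, in which case $\log l!\leq C\sqrt a$, or $\ccc^a$ occurs in the permutation representation of $A_l$ on ordered pairs. In the latter case $N$ has an orbit of at most $2l^2\leq2(a+1)^2$ circles.

Now let $M$ be connected, with highest weight $\lambda$, unit highest weight vector $e$ and Coxeter number $h$. The set $X=U(1)Me$ of all unit highest weight vectors is an orbit of $N$. Let $p=\lceil\sqrt a\,\rceil$. The vector $e^{\otimes p}$ generates an irreducible representation of highest weight $p\lambda$; call its dimension $a_p$. Applying Schur orthogonality to the projection of $\xi^{\otimes p}$ onto this representation gives, for the Hermitian product,
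\[
\sup_{x\in X}|\ip{\xi}{x}|^{2p}\leq a_p\int_M|\ip{\xi}{ge}|^{2p}\,dg.
\]
The right side has expectation $2^pp!\,a_p$. Hence $\omega(X)^2\leq2p\,a_p^{1/p}$.

Weyl's formula reads $a_p=\prod_{\beta>0}(1+pt_\beta)$, where $t_\beta=\ip{\lambda}{\beta^\vee}/\ip{\rho}{\beta^\vee}$, and likewise $a=\prod_{\beta>0}(1+t_\beta)$. If $f$ of the $t_\beta$ are nonzero, then $a_p\leq p^fa$. Each nonzero $t_\beta$ is at least $1/h$, so $a\geq(1+1/h)^f$ and $f\leq h\log_2a$. When $h\leq a^{2/5}$ it follows that $\log a_p\leq Cp$, and we are done.

Otherwise $M$ is classical of large rank $r$, and $a<(2r)^{5/2}$. Let $E$ be the defining representation of its Lie algebra. By Weyl's formula, every irreducible representation that does not occur in a product of at most two copies of $E$ and $E^*$ has dimension at least $cr^3$. Since $M$ is not standard, $\ccc^a$ is a nontrivial constituent of $E\otimes E$, $E\otimes E^*$ or $E^*\otimes E^*$. Then $a\geq cr^2$, and the elements of $X$ are tensors of rank at most two. Now \eqref{E:tensor} gives $\omega(X)^2\leq Cr\leq C\sqrt a$.
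\end{proof}

A subgroup of $U(D)$ is {\it primitive} if it permutes the summands of no nontrivial orthogonal decomposition of $\ccc^D$.

\begin{lemma}\label{L:prim}
Let $H\subset U(D)$ be closed and primitive. Then one of the following holds.
\begin{enumerate}
\item[(1)] $H$ has an orbit $X$ with $\omega(X)^2\leq C\sqrt D$.
\item[(2)] $\ccc^D=\ccc^a\otimes\ccc^b$ with $a>b$, and $H$ has an orbit $X$ with $\omega(X)^2\leq Ca$. Moreover, a simple factor of $H_0$ acts as a standard group on $\ccc^a$ and trivially on $\ccc^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $D>1$ and that $H$ contains the scalars $Z=U(1)$. We claim that there are a decomposition $\ccc^D=U_1\otimes\dots\otimes U_r$ and basic groups $M_j\subset U(U_j)$ with two properties. First, $H$ permutes the $M_j$ by conjugation. Second, if $M_j$ is connected, the projective action of $H_0$ on $U_j$ contains that of $M_j$.

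Choose a minimal nontrivial closed normal subgroup $M/Z$ of $H/Z$. It is not a torus, since tori have nontrivial finite characteristic subgroups. So it is elementary abelian, or a product of nonabelian simple groups that are all finite or all connected. By primitivity $M$ acts isotypically. Hence $\ccc^D=U\otimes U'$, where $\dim U>1$, and $M$ acts irreducibly on $U$ and trivially on $U'$. In the elementary abelian case $M$ is basic on $U$. In the other cases, $U$ is a tensor product of irreducible representations of the quasi-simple or simple factors of $[M,M]$.

Every element of $H$ has the form $h\otimes h'$. The operators $h'$ form a closed primitive group $H'\subset U(U')$, and $H_0$ maps onto the identity component of $H'/Z$. Induction on the dimension, applied to $H'$, proves the claim.

Let $a=\dim U_1$ be the largest of the dimensions, and put $b=D/a$. Suppose that $a\leq b$, so that every factor has dimension at most $\sqrt D$. As long as there are at least four factors, we can merge the two smallest and keep this property. Thus the $H$-invariant set of unit vectors $u_1\otimes\dots\otimes u_r$ consists of product vectors for a decomposition with at most three factors, each of dimension at most $\sqrt D$. Now \eqref{E:tensor} gives (1).

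If $a>b$, then $H$ normalizes $M_1$, so $H\subset N\otimes U(b)$, where $N$ is the normalizer of $M_1$ in $U(a)$. If $M_1$ is not standard, Lemma \ref{L:basic} and \eqref{E:tensor} give an orbit with $\omega(X)^2\leq C(\sqrt a+b)\leq C\sqrt D$. If $M_1$ is standard, the orbit of a product vector has $\omega(X)^2\leq Ca$. The image of $H_0$ in $PU(a)$ contains and normalizes that of $M_1$, so the two are equal. Hence a simple factor of $H_0$ acts on $\ccc^a$ as $M_1$. It acts trivially on $\ccc^b$, because its Lie algebra has no nontrivial representation of dimension less than $a$.
\end{proof}

\begin{proposition}\label{P:large}
Let $G\subset O(n+1)$ be closed and irreducible, of cohomogeneity $k\geq1$. Then $\cos\diam(S^n/G)\leq Ck^{-1/4}$. Moreover, either $\cos\diam(S^n/G)\leq Cn^{-1/4}$, or $G$ has a connected normal subgroup $K$ such that $V$ is a sum of irreducible $K$-modules $\rrr^a$, $\ccc^a$ or $\hh^{a/2}$, with $a\geq9$, on each of which $K$ acts as $SO(a)$, $SU(a)$ or $Sp(a/2)$.
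\end{proposition}

\begin{proof}
Let $W=V$ if $V$ has an invariant complex structure, and let $W=V\otimes\ccc$ otherwise. Then $W$ is complex irreducible. It suffices to find an orbit $Gv$ of small width in $W$. Indeed, in the second case we may multiply $v$ by $i$ if necessary, so that $|\mathrm{Re}\,v|\geq1/\sqrt2$. The set $G\,\mathrm{Re}\,v$ is an orthogonal projection of $Gv$, so its width is at most $\omega(Gv)$.

Choose an orthogonal decomposition $W=W_1\oplus\dots\oplus W_m$, permuted by $G$, with $m$ maximal. The summands are permuted transitively, and the stabilizer of $W_1$ acts on it as a primitive group $H\subset U(D)$. Note that $n/2\leq mD\leq n+1$. Let $X=Hv$ be the orbit given by Lemma \ref{L:prim}. Then $Gv$ is a union of $m$ congruent copies of $X$, so \eqref{E:union} and \eqref{E:width} give
\[
\cos^2\diam(S^n/G)\leq C\,\frac{\omega(X)^2+\log m}{mD}.
\]
In case (1) of the lemma this is at most $Cn^{-1/2}$, and $k\leq n$. In case (2) it is at most $C/(mb)+Cn^{-1/2}$. It remains to show that, in case (2), the group $K$ exists and $k\leq5(mb)^2$.

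Since $G_0$ preserves each $W_j$, there is a simple factor $K_j$ of $G_0$ that acts on $W_j$ by $b$ copies of its standard representation on $\ccc^a$. The $K_j$ are conjugate in $G$, but need not be distinct. Any conjugate of $K_j$ other than $K_j$ commutes with it. Such a conjugate acts on $W_j$ through $U(b)$, and hence trivially. Therefore the product $K$ of the $K_j$ is normal in $G$, and both $W$ and its real submodule $V$ decompose as stated.

Consider a factor of $K$ that acts nontrivially on $s$ of the summands $W_j$. As a real representation, their sum consists of at most $2sb$ copies of $\rrr^a$, or $sb$ copies of $\ccc^a$ or $\hh^{a/2}$. A tuple of vectors is determined by its Gram matrix up to $O(a)$, $U(a)$ or $Sp(a/2)$. So the orbit space of this factor on this sum has dimension at most $4(sb)^2+1$. The numbers $s$ add up to $m$, and thus $k\leq\dim(W/K)\leq5(mb)^2$.
\end{proof}

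A reducible action has diameter at least $\pi/2$. Since $\frac\pi2-t\leq\frac\pi2\cos t$ for $0\leq t\leq\frac\pi2$, the lower bound in Theorem B follows.

\section{Conclusions}\label{S:concl}

We first complete the proof of Theorem B. Let $m\geq2$, let $\Sigma$ be the group of signed permutation matrices of size $m$, and let $G=O(m)\times\Sigma$ act on real $m\times m$ matrices by left and right multiplication. This action is irreducible, with $n=m^2-1$ and $k=\frac12m(m+1)-1$. In particular, $n$ is even when $m$ is odd.

Let $A$ and $B$ be unit matrices. For $\sigma\in\Sigma$, the maximum of $\ip{gA\sigma}{B}$ over $g\in O(m)$ is the sum of the singular values of $A\sigma B^T$. This is at least the Euclidean norm $|A\sigma B^T|$. The mean of $|A\sigma B^T|^2$ over $\Sigma$ is $1/m$. Hence
\[
\frac\pi2-\diam(S^n/G)\geq\cos\diam(S^n/G)\geq m^{-1/2}\geq(2k)^{-1/4}.
\]

\begin{proof}[Proof of Corollary C]
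Suppose that $0<\diam(S^n/G)<\pi/4$. If $n$ is large, the second alternative of Proposition \ref{P:large} must hold. The normal subgroup $K$ is not scalar, so it is irreducible by Lemma \ref{L:normal}. Then $K$ is transitive, a contradiction. For $n=2m-1$, the value $\pi/4$ is attained by $O(m)\times O(m)$ extended by the interchange of the two factors.
\end{proof}

Table \ref{Ta:summary} collects the bounds for non-transitive groups. Its first two rows are from \cite{DGMS}.

\begin{table}[ht]
\caption{Least Diameters of Sphere Quotients}\label{Ta:summary}
\begin{tabular}{lcl}
Range&Lower bound&Sharpness\\ \hline
$n=2$&$\alpha$&attained\\
$n=3$&$\alpha/2$&attained\\
$n\geq4$&$\pi/6$&attained for $n=4,7,13$\\
$n$ large&$\pi/4$&attained for odd $n$\\
cohomogeneity $k$&$\pi/2-Ck^{-1/4}$&exponent optimal
\end{tabular}
\end{table}

We have not computed the constant $C$, nor the dimension from which Corollary C holds. Our arguments use the group throughout, so they do not address the question in \cite{GLLM} of whether a diameter gap exists for singular Riemannian foliations of spheres.

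\end{document}
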